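# Finite type orbit accumulation points in ℂ² without pseudoconvexity or real analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D\subset\mathbb C^2$ be a bounded domain with an automorphism orbit accumulating at a $C^\infty$ boundary point of finite type. We prove that $D$ is biholomorphic to the homogeneous model at that point. Neither pseudoconvexity nor real analyticity is assumed. If the rest of the boundary is $C^1$, then $D$ is biholomorphic to $\{|z|^m+|w|^2<1\}$. We also confirm a conjecture of Fu, Isaev and Krantz on $C^1$ bounded realizations of homogeneous models.

## 1. Introduction

For a real polynomial $P$ on $\mathbb C$ put
$$\rho_P=\operatorname{Re}w+P(z),\qquad \Omega_P=\{\rho_P<0\}\subset\mathbb C^2 .$$
Call $P$ *reduced* if $P\ne0$ and it contains only monomials $z^k\bar z^l$ with $k,l\ge1$. For even $m$, the domain $\Omega_{|z|^m}$ is biholomorphic to $E_m=\{|z|^m+|w|^2<1\}$.

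A point $p\in\partial D$ is an *orbit accumulation point* if $\varphi_j(x_0)\to p$ for some $x_0\in D$ and $\varphi_j\in\operatorname{Aut}(D)$. Suppose $\partial D$ is $C^\infty$ near $p$ and of finite type $m$ at $p$. After a polynomial automorphism of $\mathbb C^2$, we have $p=0$, and near $0$
$$D=\{\rho<0\},\qquad \rho=\operatorname{Re}w+r(z,\operatorname{Im}w),\qquad r(z,v)=H(z)+O(|z|^{m+1}+|zv|+v^2). \tag{1.1}$$
Here $H$ is reduced and homogeneous of degree $m$. We call $\Omega_H$ the *model at $p$*.

### Known results

Bedford and Pinchuk showed that a bounded domain in $\mathbb C^2$ with noncompact automorphism group is biholomorphic to some $E_m$ in two cases: when its boundary is smooth, pseudoconvex and of finite type [BP1, BP2], and when its boundary is real analytic [BP3]. For smooth boundaries without pseudoconvexity, Song [So] obtained this conclusion at finite type orbit accumulation points, assuming boundary regularity of the Bergman representative map. Liu [Li] obtained it for finite type domains with a hyperbolic orbit accumulation point, under a hypothesis on the Bergman kernel. He left open whether pseudoconvexity can simply be dropped.

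There are two local results. Berteloot [Be] proved that $D$, bounded or not, is biholomorphic to a homogeneous model if $\partial D$ is smooth, **pseudoconvex** and of finite type near an orbit accumulation point. Verma [V1] treated bounded domains whose boundary is **real analytic** and of finite type near that point, and extended this to certain domains in surfaces in [V2]. When $\dim\operatorname{Aut}(D)=2$, his list includes two families $\Omega_{P_1(\operatorname{Re}z)}$ and $\Omega_{P_2(|z|^2)}$ whose polynomials need not be homogeneous.

### New results

**Theorem A.** *Let $D\subset\mathbb C^2$ be a bounded domain and $p$ an orbit accumulation point. Suppose $\partial D$ is $C^\infty$ near $p$ and of finite type $m$ at $p$. Then $D$ is biholomorphic to its model $\Omega_H$ at $p$.*

*Moreover, $m$ is even and $H$ has a subharmonic minorant. If $m=2$, then $D$ is biholomorphic to the ball. If $m\ge4$, then $\dim\operatorname{Aut}(D)$ equals $4$ when $H=c|z|^m$, equals $3$ when $H-(\operatorname{Re}\alpha z)^m$ is harmonic for some $\alpha$, and equals $2$ otherwise. The identity component of $\operatorname{Aut}(D)$ is never abelian.*

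This removes real analyticity from the main theorem of [V1] and identifies the model. It also shows that the two families above never occur with a two-dimensional group, since its identity component would be abelian.

**Theorem B.** *Let $H$ be reduced and homogeneous of degree $m$. Then $\Omega_H$ is biholomorphic to a bounded domain with $C^1$ boundary if and only if $H=c|z|^m$ with $c>0$.*

For $H$ positive away from $0$, this was conjectured by Fu, Isaev and Krantz [FIK, Remark 3]. The two theorems immediately give:

**Corollary C.** *Let $D\subset\mathbb C^2$ be a bounded domain with $C^1$ boundary. If $\partial D$ is $C^\infty$ near one orbit accumulation point and has finite type $m$ at it, then $D$ is biholomorphic to $E_m$. In particular, every smoothly bounded finite type domain in $\mathbb C^2$ with noncompact automorphism group is biholomorphic to some $E_m$.*

The example in [FIK, Theorem 2] shows that non-pseudoconvex models occur in Theorem A. It also shows that the $C^1$ hypothesis in Corollary C cannot be dropped even at one point. Finite type at $p$ remains a hypothesis: we do not prove the Greene–Krantz conjecture.

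### Tools and credit

We use Pinchuk's scaling method in Catlin's coordinates [Ca] and, as in [Be], we scale twice. The use of holomorphic extension to exclude bad limits comes from [GK] and [BP3]. The metric estimate in Lemma 2.4 follows Sibony [Si]. Section 3 is in the spirit of [Oe] and [NM], but is proved here without pseudoconvexity. No boundary regularity of biholomorphisms is used.

Besides classical function theory, we quote the following facts.

* (Poletsky [Po].) For continuous $P:\mathbb C\to\mathbb R$, the function $z\mapsto\inf\langle P\circ f\rangle$ is subharmonic or identically $-\infty$. Here $\langle\cdot\rangle$ is the mean over the unit circle, and the infimum is over holomorphic polynomials with $f(0)=z$.
* The polynomial hull of a compact subset of $\mathbb C^n$ equals its plurisubharmonic hull [Hö, Theorem 4.3.4].
* The automorphism group of a Kobayashi hyperbolic domain is a Lie group. Its Lie algebra consists of the holomorphic vector fields that are complete in real time [Ko].
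* (Thullen [Th].) The $E_m$ are pairwise inequivalent, and their complete fields are polynomial. For $m\ge4$, the automorphisms of $\Omega_{|z|^m}$ are the maps $(e^{i\theta}zM'(w)^{1/m},M(w))$, where $M$ is an automorphism of the left half-plane.

## 2. Tame models and compactness

Put $\mathbf e=(0,-1)$. A *triangular map* is a map
$$F(z,w)=(\alpha z+\beta,\ \mu w+q(z)),$$
where $\alpha\neq0$, $\mu>0$ and $q$ is a holomorphic polynomial. Write $P\sim Q$ if $\rho_Q\circ F=\mu\rho_P$ for some such $F$. Equivalently, $Q(\alpha z+\beta)-\mu P(z)$ is harmonic.

If $P$ and $Q$ are reduced, their top homogeneous parts then satisfy $Q^{\rm top}(\alpha z)=\mu P^{\rm top}(z)$. If in addition $\beta=0$, then $q$ is an imaginary constant and $Q(\alpha z)=\mu P(z)$.

Call $P$ *circular* if $P\sim|z|^d$ for some even $d\geq2$. Call $P$ *tame* if it is not harmonic and has a subharmonic minorant $\not\equiv-\infty$ on $\mathbb C$. Tameness is invariant under $\sim$.

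**Lemma 2.1.** *Let $P$ be reduced and tame, and let $s$ be its largest subharmonic minorant.*

*(a) $\langle P^{\rm top}\rangle>0$. In particular, $\deg P$ is even.*

*(b) Every entire curve $\gamma=(\gamma_1,\gamma_2)$ with $\operatorname{Re}\gamma_2+s(\gamma_1)\le0$ is constant.*

*Proof.* (a) Suppose $\langle P^{\rm top}\rangle\le0$. We find a polynomial $f$ with $f(0)=0$ and $\langle P^{\rm top}\circ f\rangle<0$. If the mean is negative, take $f=\zeta$. If it is zero, $P^{\rm top}$ has a nonzero term $cz^k\bar z^l$ with $l>k$. For $f=\zeta+t\zeta^{l-k+1}$ we get
$$\langle P^{\rm top}\circ f\rangle=2\operatorname{Re}(kct)+O(|t|^2),$$
which is negative for a suitable small $t\in\mathbb C$. Now $s(z_0)\le\langle P(z_0+Rf)\rangle\to-\infty$ as $R\to\infty$, for every $z_0$. This is a contradiction.

(b) The function $s$ is finite everywhere. Otherwise its Poisson modification on a small disc around a point where $s=-\infty$ would be a larger minorant.

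Next, $s$ is not harmonic. If it were, it would be a polynomial, and $R=P-s\ge0$ would be a polynomial of some degree $d\ge2$. Then $R^{\rm top}\geq0$ has at most $d$ distinct zeros on the unit circle. So it is positive, away from $0$, on a closed sector $|\arg z-\theta|\le\pi/(2\kappa)$ with $\kappa=2d/3$. Let $u=\operatorname{Re}\big((e^{-i\theta}z)^\kappa\big)$ on this sector and $u=0$ elsewhere. This function is subharmonic and unbounded, and $u\le R+C$. Hence $s+u-C$ contradicts maximality.

The subharmonic function $\operatorname{Re}\gamma_2+s(\gamma_1)$ is bounded above, hence constant. If $\gamma_1$ were nonconstant, Picard's theorem would make $s$ harmonic off a countable set. Its Riesz measure has no atoms because $s$ is finite, so $s$ would be harmonic. Thus $\gamma_1$ is constant, and then so is $\gamma_2$. ∎

For open sets $D_j\subset\mathbb C^2$ and reduced $Q$, write $D_j\to\Omega_Q$ if the following holds. On every ball centered at $0$ we have $D_j=\{\rho_j<0\}$ for large $j$, where $\rho_j(0)=0$ and $\rho_j\to\rho_Q$ in $C^\infty$. For large $j$, the function $\rho_j$ then increases with $\operatorname{Re}w$ on that ball. In particular, $\{0\}\times[-1,0)\subset D_j$ and $0\in\partial D_j$.

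**Lemma 2.2.** *Let $D_j\to\Omega_Q$ with $Q$ not tame, and let $z_0\in\mathbb C$, $R>0$. There are a neighborhood $V$ of $z_0$, a compact $K\subset\Omega_Q$ and an index $j_0$ with this property. For $j\ge j_0$, $z\in V$ and holomorphic $g:D_j\to\mathbb C^n$, the map $g(z,\cdot)$ extends holomorphically from $\{|w|<R:(z,w)\in D_j\}$ to $\{|w|<R\}$, with values in the polynomial hull of $g(K)$.*

*Proof.* By Poletsky's theorem there is a nonconstant polynomial $f$ with $f(0)=z_0$ and $\langle Q\circ f\rangle<-R-2$. Let $\mathbb D$ be the unit disc. Choose a polynomial $q$ with $\operatorname{Re}q=Q\circ f$ on $\partial\mathbb D$ and $q(0)=\langle Q\circ f\rangle$. Put
$$G(\zeta,t)=(f(\zeta),t-q(\zeta)),\qquad S=[-L,-1]+i[-L,L],\qquad S'=S\cap\{\operatorname{Re}t\le1-L\}.$$
For large $L$, the set $K=G(\partial\mathbb D\times S)\cup G(\overline{\mathbb D}\times S')$ lies in $\Omega_Q$, and $S$ contains the disc of radius $R+1$ about $q(0)$.

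For large $j$, the Cauchy integral of $g\circ G$ in $\zeta$ is holomorphic on $\mathbb D\times\operatorname{int}S$. It equals $g\circ G$ on $\mathbb D\times\operatorname{int}S'$. The set $G^{-1}(D_j)\cap(\mathbb D\times\operatorname{int}S)$ is connected, as one sees by decreasing $\operatorname{Re}t$. So equality holds on all of it. By the maximum principle in $\zeta$, the values of the integral lie in the hull of $g(K)$. Take $V=f(\{\zeta\in\mathbb D:|q(\zeta)-q(0)|<1\})$. ∎

**Corollary 2.3.** *Let $D_j\to\Omega_Q$.*

*(a) If $Q$ is not tame and the $g_j:D_j\to\mathbb C^n$ are holomorphic and uniformly bounded, then $g_j-g_j(\mathbf e)\to0$ uniformly on $D_j\cap B$, for every bounded $B$.*

*(b) If the $g_j$ map $D_j$ biholomorphically onto a fixed bounded domain $D$, and $g_j^{-1}(x_0)$ is bounded for some $x_0\in D$, then $Q$ is tame.*

*Proof.* (a) Lemma 2.2 with $R$ arbitrarily large and Cauchy's estimates give $\partial_wg_j\to0$ uniformly on bounded parts of $D_j$. Any limit of $g_j$ on $\Omega_Q$ is therefore a bounded entire function of $z$, hence constant. Finally, each point of $D_j\cap B$ is joined to a fixed compact subset of $\Omega_Q$ by a segment in $D_j$ of bounded length, parallel to the $\operatorname{Re}w$ axis.

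(b) Otherwise (a) gives $g_j\to x_0$ uniformly on $\{0\}\times[-1,0)$. This contradicts properness of $g_j$. ∎

Let $K_A$ denote the Kobayashi metric of $A$.

**Lemma 2.4.** *Let $H$ be a homogeneous real polynomial of positive degree with $\mu=\langle H\rangle>0$. There are a compact set $\Gamma$ disjoint from $\overline{\Omega_H}$, a bounded neighborhood $B$ of $0$, and $r_0,c>0$ such that every open set $A$ disjoint from $\Gamma$ has these properties.*

*(a) $A$ carries a bounded continuous plurisubharmonic function $u_A\ge0$ that vanishes outside $B$ and satisfies $u_A(x)\to\mu/8$ as $x\to0$.*

*(b) $K_A(x;\xi)\ge c|\xi|$ for $x\in A$ with $|x|\le r_0$.*

*Proof.* Choose a polynomial $q$ with $q(0)=0$ and $\operatorname{Re}q=H-\mu$ on $|z|=1$. Put $W=w+q(z)$ and
$$B=\{|z|<1,\ -\mu/2<\operatorname{Re}W<N,\ |\operatorname{Im}W|<L\}.$$
Let $\Gamma$ be the union of the closed faces $|z|=1$ and $\operatorname{Re}W=N$. For large $N$, we have $\rho_H>0$ on $\Gamma$. For large $L$, we have $\operatorname{Re}(W+W^2/\mu)\le-\mu/4$ on the other faces. So for small $\eta>0$ the function
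$$u=\operatorname{Re}(W+W^2/\mu)+\mu/8+\eta(|z|^2+|w|^2)$$
is negative on those other faces. Define $u_A=\max(u,0)$ on $A\cap B$ and $u_A=0$ on $A\setminus B$. This proves (a).

Choose $r_0$ so that the closed ball of radius $2r_0$ about $0$ lies in $B\cap\{u>0\}$. Let $\chi$ be smooth and nondecreasing, with $\chi(t)=t$ for $t\le1/2$ and $\chi(t)=1$ for $t\ge1$. For a large $C$ independent of $A$ and $x$, the function
$$U(y)=\log\chi(|y-x|^2/r_0^2)+C\big(u_A(y)-\sup\nolimits_Bu\big)$$
is plurisubharmonic and nonpositive on $A$. If $f:\mathbb D\to A$ is holomorphic and $f(0)=x$, the maximum principle gives $U(f(\zeta))\le2\log|\zeta|$. Hence $|f'(0)|^2\le r_0^2\exp(C\sup_Bu)$. ∎

**Lemma 2.5.** *Let $D_j\to\Omega_Q$ with $Q$ tame. Let $X\subset\mathbb C^n$ be a domain, and let $h_j$ be holomorphic maps into $D_j$, defined near each compact subset of $X$ for large $j$. If $h_j(a_j)$ is bounded for some sequence $a_j$ in a compact subset of $X$, then $(h_j)$ is locally uniformly bounded.*

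*Proof.* Let $d=\deg Q$ and $\delta_R(z,w)=(R^{1/d}z,Rw)$. Apply Lemma 2.4 to $Q^{\rm top}$, and put $B_0=\{|x|\le r_0\}$. Since $R^{-1}\rho_Q\circ\delta_R\to\rho_{Q^{\rm top}}$, the set $\delta_R\Gamma$ misses $\overline{\Omega_Q}$ for $R\ge R_0$. It therefore misses $D_j$ for $j\ge j(R)$, and then
$$K_{D_j}(x;\xi)\ge c|\delta_R^{-1}\xi|\qquad(x\in D_j\cap\delta_RB_0).\tag{2.1}$$
So a path in $D_j$ from $\delta_{R/2}B_0$ to the complement of $\delta_RB_0$ has Kobayashi length at least $c'=cr_0(1-2^{-1/d})$. For fixed $R\ge R_0$ and $N$, and large $j$, a path from $\delta_RB_0$ that leaves $\delta_{2^NR}B_0$ thus has length at least $Nc'$. The lemma follows because holomorphic maps do not increase Kobayashi length. ∎

Taking $D_j=\Omega_Q$ in (2.1) shows that tame models are hyperbolic.

**Proposition 2.6.** *Let $h_j:A_j\to B_j$ be biholomorphisms.*

*(a) Suppose each of $(A_j)$, $(B_j)$ either converges to a tame model or is a fixed bounded domain, and call the limits $A,B$. If $h_j(a)=b$ for fixed $a\in A$, $b\in B$, then a subsequence converges to a biholomorphism $A\to B$.*

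*(b) Suppose $A_j\to\Omega_P$, $B_j\to\Omega_Q$ and $h_j(\mathbf e)=\mathbf e$. If one of $P,Q$ is tame, so is the other, and hence (a) applies.*

*Proof.* (a) By Lemma 2.5 and Montel's theorem we may assume $h_j\to h$ and $h_j^{-1}\to g$. Near $a$ we have $g\circ h=\mathrm{id}$. By Hurwitz's theorem, $h$ and $g$ are injective, and each point of $h(A)$ has a neighborhood contained in $B_j$ for all large $j$. Hence $h(A)\subset B$. Likewise $g(B)\subset A$, so $h$ and $g$ are mutually inverse.

(b) Suppose $Q$ is tame and $P$ is not. By Lemma 2.5 we may assume $h_j\to h:\Omega_P\to\overline{\Omega_Q}$. By Lemma 2.2 and Vitali's theorem, the extensions of $h_j(0,\cdot)$ converge to an entire curve $\gamma$. Each value of $\gamma$ lies in the polynomial hull of a compact subset of $\overline{\Omega_Q}$. Thus $\operatorname{Re}\gamma_2+s(\gamma_1)\le0$, where $s$ is the largest subharmonic minorant of $Q$. By Lemma 2.1(b), $\gamma\equiv\mathbf e$. But the extension of $h_j(0,\cdot)$ sends $0$ into $\partial B_j$, so $\gamma(0)\in\partial\Omega_Q$. This is a contradiction. ∎

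## 3. Maps between tame models

For tame $P$, let $\mathfrak g(P)$ be the finite-dimensional real Lie algebra of complete holomorphic fields on $\Omega_P$. It contains $T=i\partial_w$, and $[T,Y]=i\partial_wY$, where the derivative acts on the coefficients.

**Lemma 3.1.** *Every $Y=A\partial_z+B\partial_w\in\mathfrak g(P)$ is polynomial and satisfies*
$$\operatorname{Re}(B+2AP_z)=0\quad\text{on }\partial\Omega_P.\tag{3.1}$$

*Proof.* We may assume $P$ is reduced, of degree $d$. Since $\operatorname{ad}T$ acts on a finite-dimensional space, $A$ and $B$ satisfy a linear differential equation in $w$ with constant coefficients. They therefore extend to entire functions. Completeness forces $Y$ to be tangent to the boundary, which is (3.1).

Complexify (3.1), writing $\zeta,\omega$ for $\bar z,\bar w$:
$$B(z,w)+2A(z,w)P_z(z,\zeta)=-\bar B(\zeta,\omega)-2\bar A(\zeta,\omega)P_\zeta(z,\zeta)$$
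on $\{w+\omega+2P(z,\zeta)=0\}$. Apply the tangent field $\partial_\zeta-2P_\zeta\partial_\omega$ and set $\omega=0$. This shows that $A(z,-2P(z,\zeta))P_{z\zeta}(z,\zeta)$ is a polynomial in $z$ of degree at most $2d$. An entire rational function is a polynomial. So $A$ and $B$, evaluated at $(z,-2P(z,\zeta))$, are polynomials in $z$ of degree at most $3d$, with coefficients entire in $\zeta$.

Let $k=\deg_zP\ge1$. As $z\to\infty$, $P(z,\zeta)/z^k$ tends to a nonconstant polynomial in $\zeta$ that vanishes at $0$. So for large $|z|$, the set $\{-2P(z,\zeta):|\zeta|\le1\}$ contains a disc $|w|\le c|z|$. Hence $|A|+|B|\le CR^{3d}$ on $\{|z|=R,\ |w|=cR\}$ for large $R$. Cauchy's estimates finish the proof. ∎

**Lemma 3.2.** *Let $P$ be tame and not circular. Every $Y\in\mathfrak g(P)$ has the form*
$$(\alpha z+\beta)\partial_z+(\mu w+b(z))\partial_w,\qquad\mu\in\mathbb R.\tag{3.2}$$
*After a triangular change of coordinates, one of the following holds, with $c\in\mathbb R$ and $\theta\in\mathbb R\setminus\{0\}$:*

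* *(N0) $Y=cT$;*
* *(N1) $P=p(\operatorname{Re}z)$ and $Y=i\theta\partial_z+cT$;*
* *(N2) $P=p(|z|^2)$ and $Y=i\theta z\partial_z+cT$;*
* *(N3) $P$ is reduced and homogeneous, and $Y=\alpha z\partial_z+\mu w\partial_w+cT$ with $\mu\ne0$.*

*In (N1) and (N2), $p$ has positive leading coefficient. In (N1), its degree is even and at least $4$.*

*Proof.* The last two assertions follow from Lemma 2.1(a) and non-circularity. Triangular changes preserve the degree of $Y$ in $w$, and they multiply $T$ by a positive constant.

*Step 1: fields $a(z)\partial_z+(\mu w+b(z))\partial_w$ with $\mu$ real.* Here (3.1) reads $\operatorname{Re}(b+2aP_z)=\mu P$. With $\lambda=P_{z\bar z}$ this gives
$$(a\lambda)_z+(\bar a\lambda)_{\bar z}=\mu\lambda .$$
Comparing degrees in $z$ shows that $a=\alpha z+\beta$.

If $\alpha\ne0$, arrange that $\beta=0$ and $P$ is reduced. Then $b$ is an imaginary constant, and $k\alpha+l\bar\alpha=\mu$ for each monomial $z^k\bar z^l$ of $P$. This gives (N3) if $\mu\neq0$ and (N2) if $\mu=0$.

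If $\alpha=0$, comparing total degrees gives $\mu=0$. If also $\beta=0$, we get (N0). Otherwise $\lambda$ is constant in the direction $\beta$, and we get (N1).

*Step 2: degree one in $w$.* Let $Y=(a_0+wa_1)\partial_z+(b_0+wb_1)\partial_w$, where $a_i,b_i$ depend only on $z$. By Step 1, $[T,Y]$ has type (N0), (N1) or (N2). In case (N0), Step 1 applies to $Y$. In the other two cases $b_1=c$, and $a_1$ is $\theta$ or $\theta z$ respectively. Then (3.1) at $w=-P(z)$ becomes
$$\operatorname{Re}(b_0+2a_0P_z)=P\,(c+2a_1P_z).$$

In case (N2), average over $|z|^2=t$. The left side has degree at most $\deg p$ in $t$, while the right side has degree $2\deg p$. This is impossible.

In case (N1), put $x=\operatorname{Re}z$, $d=\deg p$ and $N=\max(\deg b_0,\deg a_0+d-1)$. The right side has degree $2d-1$, so $N\ge2d-1$. The terms of degree $N$ give
$$\operatorname{Re}(b'z^N)+x^{d-1}\operatorname{Re}(a'z^{N-d+1})=c'x^N,\qquad(a',b')\ne(0,0).$$
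No nonzero harmonic polynomial is divisible by $x^2$. Hence $b'=0$ and then $a'=0$, a contradiction.

*Step 3: higher degree in $w$ is impossible.* Otherwise, by applying $\operatorname{ad}T$ we find $Y$ of degree exactly two in $w$. By Step 2, $[T,Y]$ has type (N3). So we may assume $P$ is reduced and homogeneous of degree $d$, with $2\operatorname{Re}(\alpha zP_z)=\mu P$ and $\mu\neq 0$.

Give $z,w$ the weights $1,d$. Each weighted homogeneous component of $Y$ satisfies (3.1). The component of weight $d$ is
$$-i\big[(\alpha zw+az^{d+1})\partial_z+(\tfrac12\mu w^2+bz^{2d})\partial_w\big],\qquad a,b\in\mathbb C.$$
Setting $w=-P$ in (3.1), we see that
$$bz^{2d}+2az^{d+1}P_z-2\alpha zPP_z$$
is real. Let $\kappa\le d-2$ be the highest Fourier frequency of $P$ on the unit circle. The expression has no frequency below $-2\kappa$, hence none above $2\kappa$. The frequencies $2d$ and $d+\kappa$ give $b=a=0$. So $\alpha zP_z$ is real and equals $\mu P/2$. All monomials of $P$ thus have the same degree in $z$. Since $P$ is real and tame, it is circular, a contradiction. ∎

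**Lemma 3.3.** *Let $P$ be tame and not circular, and let $0\ne Y\in\mathfrak g(P)$. If the flow of $iY$ on $\Omega_P$ exists for all positive times, then $Y$ has type (N0) with $c>0$, or type (N2) with $\theta>0$ and $c\ge0$.*

*Proof.* Note that $iT=-\partial_w$, which settles (N0). In (N3), the flow of $iY$ rotates the line $z=0$ about a point, so it leaves the half-plane. In (N1), $\operatorname{Re}z$ and $\operatorname{Re}w$ move linearly, so $\rho_P\to+\infty$. In (N2), the flow is $(e^{-\theta t}z,w-ct)$. The line $z=0$ forces $c\ge0$, and the other points force $\theta>0$. ∎

**Proposition 3.4.** *Let $P,Q$ be tame and let $F:\Omega_P\to\Omega_Q$ be biholomorphic. Then $P\sim Q$. If $P$ is not circular, then $F$ is triangular.*

*Proof.* By (3.2), $\mathfrak g(P)$ is solvable when $P$ is not circular. It is not solvable when $P$ is circular. So either both polynomials are circular, and Thullen's theorem applies, or neither is.

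In the latter case take $P$ reduced and apply Lemma 3.3 to $Y=F_*T$. Suppose $Y$ has type (N2). Translation to the left in $w$ maps $\Omega_Q$ into itself. So the flow of $iY$ carries the vector $\partial_z$ at a point of $\{z=0\}$ to vectors of Kobayashi length $O(e^{-\theta t})$. But (2.1), with $R$ a large multiple of $t$, gives
$$K_{\Omega_P}((z,w-t);\xi)\ge c'|\xi|/t$$
for fixed $(z,w)$ and large $t$. This is a contradiction.

Hence $F_*\partial_w=c\,\partial_w$ with $c>0$, and $F=(F_1(z),cw+q(z))$ with $F_1,q$ entire. The same holds for $F^{-1}$, so $F_1$ is affine. Comparing slices gives $\operatorname{Re}q=cP-Q\circ F_1$, so $q$ is a polynomial. ∎

## 4. Proof of Theorem A: scaling

Assume (1.1), and let $x_j=\varphi_j(x_0)\to0$. From now on $\delta_s(z,w)=(s^{1/m}z,sw)$. We write $a\simeq b$ when $a/b\to1$.

### 4.1. Coordinates

Let $\mathcal G$ be the group of maps $(\tau z+\beta,\lambda w+q(z))$ with $\tau>0$, $\lambda\in\mathbb C^*$ and $\deg q\le m$. Suppose $\rho(b)=0$ and $\rho_w(b)\ne0$. There is a unique $\Phi_b=\Phi^\rho_b\in\mathcal G$ with $\tau=1$ and $\Phi_b(0)=b$ such that
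$$\rho\circ\Phi_b=\operatorname{Re}w+\sum_{k,l\ge1,\ k+l\le m}c_{kl}(b)z^k\bar z^l+O(|z|^{m+1}+|zw|+|w|^2).$$
Indeed, $\lambda=1/(2\rho_w(b))$, and the coefficients of $q$ are found recursively. The map $\Phi_b$ and the $c_{kl}(b)$ depend smoothly on $b$ and on the $m$-jet of $\rho$ at $b$. For (1.1), $\Phi_0=\mathrm{id}$.

Let $L\in\mathcal G$ have $z$-multiplier $\tau$, and let $\tilde\rho=\varepsilon^{-1}\rho\circ L$ with $\varepsilon>0$. Uniqueness gives
$$\Phi^{\tilde\rho}_{b}(z,w)=L^{-1}\Phi^\rho_{L(b)}(\tau z,\varepsilon w),\qquad \tilde c_{kl}(b)=\tau^{k+l}\varepsilon^{-1}c_{kl}(L(b)).\tag{4.1}$$

Each $x\in D$ near $0$ equals $\Phi_b(0,-\varepsilon)$ for a unique nearby $b\in\partial D$ and small $\varepsilon=\varepsilon(x)>0$. We have $\varepsilon(x)\simeq-\rho(x)$ as $x\to0$. Define $\tau=\tau(x)>0$ by $\max|c_{kl}(b)|\tau^{k+l}=\varepsilon$, and put
$$S_x(z,w)=\Phi_b(\tau z,\varepsilon w).$$
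Then $S_x(\mathbf e)=x$, $\tau^m=O(\varepsilon)$ and $\varepsilon=O(\tau^2)$. By Taylor's formula, every sequence $x\to0$ has a subsequence along which $\varepsilon^{-1}\rho\circ S_x\to\rho_Q$ smoothly on compact sets. Thus $S_x^{-1}D\to\Omega_Q$. Here $Q$ is reduced, $\deg Q\le m$, and the part of $Q$ of degree $m$ is $(\lim\tau^m/\varepsilon)H$.

The same construction applies at every point $y$ of a model $\Omega_P$ with $P$ reduced and $\deg P\le m$. In that case $\varepsilon(y)=-\rho_P(y)$, the map $S_y$ is triangular, and $S_y^{-1}\Omega_P=\Omega_{P_y}$. The polynomial $P_y$ is reduced, has the same degree as $P$, and its largest coefficient has modulus $1$.

### 4.2. First scaling

We have $\delta_s^{-1}D\to\Omega_H$ as $s\to0$. Choose $s_j\to0$ with $\delta_{s_j}^{-1}x_j$ bounded. Corollary 2.3(b), applied to $\varphi_j^{-1}\delta_{s_j}$, shows that **$H$ is tame**. In particular, $m$ is even.

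Pass to a subsequence with $S_{x_j}^{-1}D\to\Omega_P$. The same corollary shows that $P$ is tame. By Proposition 2.6(a), we may assume that $S_{x_j}^{-1}\varphi_j$ converges to a biholomorphism
$$f:D\to\Omega_P .$$
It follows that $\varphi_j\to0$ locally uniformly on $D$. It remains to prove that $P\sim H$.

### 4.3. Second scaling

Put $y_s=(z_s,w_s)=f(0,-s)$ and $h_s=S_{y_s}^{-1}f\delta_s$, so that $h_s(\mathbf e)=\mathbf e$. By Proposition 2.6(b), every sequence $s\to0$ has a subsequence along which $P_{y_s}\to Q$ with $Q$ tame, and $h_s$ tends to a biholomorphism $h:\Omega_H\to\Omega_Q$. By Proposition 3.4, $Q\sim H$. Hence $\deg P=m$ and $P^{\rm top}=\kappa H$ with $\kappa>0$. Since every such $Q$ has degree $m$, the numbers $\tau(y_s)^m$ and $\varepsilon(y_s)$ are comparable as $s\to0$.

Suppose $H$ is not circular. Every such $h$ is then triangular and fixes $\mathbf e$, so $\rho_Q\circ h=\rho_H$. Evaluating at $(0,-1/2)$ gives
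$$\varepsilon(y_{s/2})/\varepsilon(y_s)\to1/2 .$$
Thus $\varepsilon(y_s)\to0$ along $s=2^{-j}$. The mixed coefficients of $P(z_s+\cdot)$ of degree $k<m$ are $O(\varepsilon/\tau^k)=O(\varepsilon^{1-k/m})$. Therefore $\Delta P(z_s+\cdot)\to\kappa\Delta H$.

The set of translates of a real polynomial $\lambda$ on $\mathbb C$ is closed. To see this, let $d=\deg\lambda\geq1$ and suppose $\lambda(z_j+\cdot)$ converges. The terms of degree $d-1$ show that $z_j$ is bounded, unless after a rotation $\lambda^{\rm top}=c(\operatorname{Re}z)^d$. In that case $\operatorname{Re}z_j$ is bounded, and the polynomial map $t\mapsto\lambda(it+\cdot)$ on $\mathbb R$ is either constant or proper. So we can always take $z_j$ bounded.

Consequently $\Delta P(z_0+\cdot)=\kappa\Delta H$ for some $z_0$, and $P\sim H$.

## 5. Proof of Theorem A: the circular case

We may now assume $H=|z|^m$ with $m=2n$. If $m=2$, then $P=\kappa|z|^2$ and we are done. Let $m\ge4$. After a triangular change,
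$$P=|z|^m+\sum_{k,l\geq1,\ k+l<m}p_{kl}z^k\bar z^l,\qquad p_{n,n-1}=0 .$$
The last condition can be arranged because translation by $\beta$ adds $n\bar\beta$ to that coefficient.

**Suppose that some $p_{kl}\ne0$, and fix this pair $(k,l)$.** We will derive a contradiction from the total rotation of a Jacobian along a translation orbit.

The normalization forces $\beta=0$ in any triangular equivalence of $P$ with itself or with $|z|^m$. So $P$ is not circular. By Proposition 3.4, every automorphism of $\Omega_P$ is triangular, with $\mu=|\alpha|^m=|\alpha|^{k+l}$. It therefore has the form $(\alpha z,w+it)$.

Put $\psi=f^{-1}$ and $\Pi=\{\operatorname{Re}w\le-1\}$, and define
$$\gamma(w)=\psi(0,w),\qquad J(w)=\det\psi'(0,w).$$
Write $\varepsilon(w)=\varepsilon(\gamma(w))$ when $\gamma(w)$ is near $0$. Since $\varphi_j(\gamma(-1))\to0$,
$$\gamma(-1+it_j)\to0\quad\text{for some sequence with }|t_j|\to\infty.\tag{5.1}$$

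**Lemma 5.1.** *Let $w_j=-\sigma_j+it_j\in\Pi$ be any sequence with $\gamma(w_j)\to0$. Along a subsequence there is an automorphism $M$ of the left half-plane with $M(-1)=-1$ such that, locally uniformly in $w$,*
$$\frac{\varepsilon(\sigma_jw+it_j)}{\varepsilon(w_j)}\to-\operatorname{Re}M(w),\qquad \frac{J(\sigma_jw+it_j)}{J(w_j)}\to\Big(\frac{M'(w)}{M'(-1)}\Big)^{1+1/m}.$$

*Proof.* Let $L_j(z,w)=(\sigma_j^{1/m}z,\sigma_jw+it_j)$ and $h_j=S_{\gamma(w_j)}^{-1}\psi L_j$. We may assume $\sigma_j\to\sigma\in[1,\infty]$. Then $L_j^{-1}\Omega_P\to\Omega_{P_*}$, where $P_*=P(\sigma^{1/m}z)/\sigma$ if $\sigma<\infty$, and $P_*=|z|^m$ otherwise. By Proposition 2.6(b), a subsequence of $h_j$ tends to a biholomorphism $h:\Omega_{P_*}\to\Omega_Q$ of tame models that fixes $\mathbf e$.

If $\sigma<\infty$, then $h$ is triangular, so
$$h(z,w)=(\alpha z,w),\qquad Q(\alpha z)=P_*(z).\tag{5.2}$$
If $\sigma=\infty$, then $h$ is an automorphism of $\Omega_{|z|^m}$ followed by a triangular map. The latter has $\beta=0$ because $h(\mathbf e)=\mathbf e$. In both cases $h=(\alpha zM'(w)^{1/m},M(w))$ for some $\alpha$ and $M$. The claims follow because $\rho_Q(h(0,w))=\operatorname{Re}M(w)$, and $L_j$ and $S_x$ have constant Jacobians. ∎

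**Lemma 5.2.** *There are a smooth real function $V$ near $0\in\mathbb C^2$ and a smooth complex function $a$ near $0\in\mathbb R$, both vanishing at $0$, with the following property. Write $v(t)=V(\gamma(-1+it))$, $\varepsilon=\varepsilon(-1+it)$ and $A=J(-1+it)/\varepsilon$. Along any sequence of $t$ with $\gamma(-1+it)\to0$,*
$$v'(t)\simeq\varepsilon,\qquad|A|^m\simeq\varepsilon,\qquad a(v(t))A^k\bar A^l/\varepsilon\to p_{kl},\tag{5.3}$$
*and $|\gamma(-1+it)|=O(|v(t)|+\varepsilon^{1/m})$.*

*Proof.* Parametrize $\partial D$ by $(z,\operatorname{Im}w)$. By (4.1) with $L=\delta_s$,
$$s^{-1/m}c_{n,n-1}(s^{1/m}z,0)\to n\bar z\qquad(s\to0).$$
By the implicit function theorem, the set $\{c_{n,n-1}=0\}$ near $0$ is a smooth curve $b(v)$, parametrized by $v=\operatorname{Im}w$. The second component of $b'(0)$ is $i$. So $(z,u,v)\mapsto\Phi_{b(v)}(z,u)$, with $u,v$ real, is a local diffeomorphism at $0$. Define
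$$V(\Phi_{b(v)}(z,u))=v,\qquad a(v)=c_{kl}(b(v)).$$

It suffices to prove the assertions along a subsequence on which (5.2) holds, with $P_*=P$. Let $x_j'=\gamma(-1+it_j)$, $S_j=S_{x_j'}$ and $\rho_j=\varepsilon^{-1}\rho\circ S_j\to\rho_Q$. Then $\tau^m/\varepsilon\to|\alpha|^{-m}$.

For $\rho_Q$, the function $c_{n,n-1}$ equals $n|\alpha|^{-m}\bar z$. So the corresponding function for $\rho_j$ has a zero $b_j'\to0$. By (4.1), $S_j(b_j')=b(v_j)$ for some $v_j\to0$, and
$$S_j^{-1}\Phi_{b(v_j)}(\tau z,\varepsilon w)\to(z,w),\qquad \tau^{k+l}a(v_j)/\varepsilon\to p_{kl}\,\alpha^{-k}\bar\alpha^{-l}.\tag{5.4}$$

By smoothness, $\Phi_{b(v)}^{-1}\Phi_{b(v+\theta)}(x)=x+\theta\,\Xi(v,\theta,x)$, where $\Xi$ is smooth and $\Xi(0,0,0)=b'(0)$. Since $\varepsilon/\tau\to0$, it follows that
$$S_j^{-1}\Phi_{b(v_j+\varepsilon\theta)}(\tau z,\varepsilon u)\to(z,u+i\theta)$$
in $C^1$ on compact sets of $(z,u,\theta)$. Inverting gives
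$$(V\circ S_j-v_j)/\varepsilon\to\operatorname{Im}w\quad\text{in }C^1\text{ near }\mathbf e .$$
Together with (5.2), this yields $v(t_j)=v_j+o(\varepsilon)$ and $v'(t_j)\simeq\varepsilon$.

Taking Jacobians in $\psi L_j=S_jh_j$ gives $A\simeq\tau\alpha$. With (5.4), this proves the rest of (5.3). Finally, $|x_j'-b(v_j)|=O(\tau)$. ∎

From (5.3) we obtain
$$|a(v(t))|\simeq|p_{kl}|\,\varepsilon^{1-(k+l)/m}.\tag{5.5}$$
Since $a(v)=O(|v|)$, this gives $\varepsilon=O(|v(t)|)$. Hence there are a neighborhood $U$ of $0$ and a constant $C$ such that
$$\gamma(-1+it)\in U\ \Longrightarrow\ v'(t)>0\ \text{ and }\ 0<|\gamma(-1+it)|\le C|v(t)|^{1/m}.\tag{5.6}$$

**Lemma 5.3.** *$\gamma(w)\to0$ as $w\to\infty$ in $\Pi$.*

*Proof.* Suppose $\gamma(-1+it_j)\to0$ with $t_j\to+\infty$. For large $j$, move $t$ away from $t_j$ in the direction in which $|v|$ decreases. By (5.6), $v$ never vanishes, and the curve stays forever in the ball of radius $C|v(t_j)|^{1/m}$ about $0$. For large $j$ this ball omits $\gamma(-1)$, so the direction is that of increasing $t$. Thus $\gamma(-1+it)\to0$ as $t\to+\infty$. The same reasoning applies at $-\infty$.

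By (5.1), $\gamma\to0$ along one end of $\partial\Pi$. By Lindelöf's theorem, $\gamma(-\sigma)\to0$ as $\sigma\to\infty$.

Suppose $0$ is not a cluster value along the other end. Apply Lemma 2.4(a) to $\delta_s^{-1}D$ with $s$ small. We get a bounded plurisubharmonic function $u$ on $D$, with limit $u_0>0$ at $0$, such that $u\circ\gamma$ vanishes far out on that other end. The Poisson inequality on $\Pi$ gives $\limsup_{\sigma\to\infty} u(\gamma(-\sigma))\le u_0/2$, a contradiction.

So $\gamma\to0$ along both ends, and the Poisson formula finishes the proof. ∎

**Lemma 5.4.** *We have $\varepsilon(-1+it)=|t|^{-2+o(1)}$ as $|t|\to\infty$, and $J(\sigma w)/J(-\sigma)\to(-w)^{-2-2/m}$ as $\sigma\to\infty$.*

*Proof.* Put $y=1/\varepsilon$. For $M$ as in Lemma 5.1, a direct computation gives
$$-1/\operatorname{Re}M(-\sigma)=\lambda\sigma+(1-\lambda)/\sigma$$
for some $\lambda\in[0,1]$, with $\lambda=1$ only for $M=1/w$. Lemmas 5.1 and 5.3 therefore give
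$$y(-\sigma/2+it)+y(-2\sigma+it)=(\tfrac52+o(1))\,y(-\sigma+it)$$
as $-\sigma+it\to\infty$ in $\Pi$.

Fix $t$, and repeatedly double $\sigma$, or repeatedly halve it. The successive ratios $r_j$ of the values of $y$ satisfy $r_{j+1}=\frac52-1/r_j+o(1)$. So, far out in $\Pi$,
$$r_j\ge1\ \Longrightarrow\ r_{j+1}\ge1\ \text{ and }\ |r_{j+1}-2|\le\tfrac12|r_j-2|+o(1).\tag{5.7}$$

First take $t=0$ and $\sigma=2^j$. Since $y\to\infty$, we have $r_j\ge1$ for arbitrarily large $j$. Hence $r_j\to2$. So the only possible $M$ for $w_j=-2^j$ is $1/w$. Locally uniform convergence now gives the assertion about $J$, and also
$$y(-\sigma)=\sigma^{1+o(1)},\qquad y(\sigma w)/y(-\sigma)\to-1/\operatorname{Re}(1/w).$$

In particular, $y(-|t|+it)=|t|^{1+o(1)}$ and $y(-|t|/2+it)/y(-|t|+it)\to5/4$. Starting from $\sigma=|t|$, halve $\sigma$ until it lies in $[1,2)$. The errors in (5.7) are uniformly small, because every point involved has modulus at least $|t|$. So $y$ is multiplied by $|t|^{1+o(1)}$ in total. By Lemma 5.1, the final value is comparable to $y(-1+it)$. ∎

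**The contradiction.** We know that $v(t)\to0$ at both ends and that $v'(t)=|t|^{-2+o(1)}$. Hence
$$v(t)=-\operatorname{sgn}(t)\,|t|^{-1+o(1)} .$$
By (5.5), $|a(v)|=|v|^{2(1-(k+l)/m)+o(1)}$. The exponent $2(1-(k+l)/m)$ is less than $2$, and $a$ is smooth with $a(0)=0$. Therefore
$$a'(0)\ne0,\qquad k+l=m/2 .$$

By (5.3), $(J/|J|)^{k-l}$ now has opposite limits at the two ends of $\partial\Pi$. So $k\neq l$. A continuous branch of $\arg J$ on $\Pi$ has finite limits $\theta_\pm$ at $-1\pm i\infty$, and
$$(k-l)(\theta_+-\theta_-)\in\pi+2\pi\mathbb Z.\tag{5.8}$$

Lemmas 5.1 and 5.3 give $|J'/J|\le C/|\operatorname{Re}w|$ on $\Pi$. Hence $\arg J=O(\log(2+|w|))$. By the Phragmén–Lindelöf principle, $\arg J$ is bounded and equals its Poisson integral. Thus
$$\arg J(w)=\frac{\theta_++\theta_-}2-\frac{\theta_+-\theta_-}{\pi}\arg(-w)+o(1)\qquad(w\to\infty).$$
Comparison with Lemma 5.4 gives $\theta_+-\theta_-=(2+2/m)\pi$. By (5.8), $2(k-l)/m$ is an odd integer. This is impossible, because $|k-l|<k+l=m/2$.

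Hence $P=|z|^m$, and $D$ is biholomorphic to $\Omega_H$ in all cases.

**The automorphism group.** The algebra $\mathfrak g(H)$ contains $T$ and $E=\frac zm\partial_z+w\partial_w$, and $[T,E]=T$. The dimension for circular $H$ is classical. For other $H$, subtract a multiple of $E$ from (3.2) to make $\mu=0$. Comparing top parts shows that (N2) cannot occur, and that (N1) occurs exactly when $H\sim(\operatorname{Re}z)^m$. The direction of translation is then unique, since $\Delta H$ is nonconstant. This gives the stated dimensions and completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *Let $P$ be reduced, and let $\psi:\Omega_P\to D$ be a biholomorphism onto a bounded domain with $C^1$ boundary. Then $\partial D$ contains no nonconstant analytic disc.*

*Proof.* *Step 1: charts.* Every irreducible curve germ in $\partial D$ is smooth. Indeed, write $\partial D$ locally as $\operatorname{Re}w=r(z,\operatorname{Im}w)$ with $|dr|\le1$. For two boundary points with the same $z$, the difference $\omega$ of their $w$-coordinates satisfies $|\operatorname{Re}\omega|\le|\operatorname{Im}\omega|$. So the germ does not lie in a line $z=\text{const}$, and it has an injective parametrization $(t^k,w(t))$. If $k>1$, the nonconstant function $w(t)-w(e^{2\pi i/k}t)$ is open at $0$ and violates this inequality.

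Such a curve therefore has *adapted charts*. These are coordinate bidiscs of some radius $r_0$ in which the curve is $\{w=0\}$ and $D=\{\operatorname{Re}w<r(z,\operatorname{Im}w)\}$, with $r=r(z,v)$ of class $C^1$ and $r(z,0)=0$. In such a chart, $w$ omits $[0,\infty)$ on $D$. The images of $D$ under $(z,w)\mapsto(z,jw)$ have defining functions converging locally uniformly to that of
$$\mathcal N=\{|z|<r_0,\ \operatorname{Re}w<r_v(z,0)\operatorname{Im}w\}.$$

*Step 2: a limit map.* Suppose $\partial D$ contains a curve. Fix an adapted chart with origin $a$, and let $x_j=(0,-1/j)$ in it. Put
$$\psi_j=\psi\circ S_{\psi^{-1}(x_j)}:\Omega_{Q_j}\to D,$$
using §4.1 with $m=\deg P$. We may assume $Q_j\to Q$ and $\psi_j\to\chi:\Omega_Q\to\overline D$. For any adapted chart put, where defined,
$$\Lambda_j=(z\circ\psi_j,\ j\,w\circ\psi_j),\qquad\Theta_j=\Lambda_j^{-1}.$$

We claim that $Q$ is tame. Otherwise Corollary 2.3(a) gives $\psi_j\to a$ uniformly on bounded parts of $\Omega_{Q_j}$. For the first chart, $\Lambda_j$ is then defined on $\Omega_{Q_j}\cap\{|x|<R_j\}$ for some $R_j\to\infty$. Compose its second component with a conformal map of $\mathbb C\setminus[0,\infty)$ onto a disc, and apply the corollary again. We get $\Lambda_j\to\mathbf e\in\mathcal N$ uniformly on $\{0\}\times[-1,0)$. This contradicts properness of $\psi_j$.

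By Lemma 2.5, we may assume that $\Theta_j\to\Theta$ on $\mathcal N$ for the first chart. Near $\mathbf e$ we have $\chi\circ\Theta(z,w)=(z,0)$, so $\chi$ is nonconstant. Since $\chi(\mathbf e)\notin D$, Hurwitz's theorem gives $\det\chi'\equiv0$. Also $\chi(\Omega_Q)\subset\partial D$. For if $\chi(y)\in D$, then Lemma 2.5 applied to $\psi_j^{-1}$ would give a left inverse of $\chi$ near $y$.

*Step 3: a complete field.* Given $y\in\Omega_Q$, choose a complex line through $y$ on which $\chi$ is nonconstant. By Step 1, the image of its germ at $y$ is $\{w=0\}$ in an adapted chart. The rank theorem, at a nearby generic point of the line, shows that $w\circ\chi$ vanishes on an open set. Hence it vanishes near $y$.

Call $y$ *good* if, in this chart, $\Lambda_j$ converges near $y$ to an injective map $\Lambda$. A change of adapted chart composes $\Lambda$ with a map $(g(z),u(z)w)$. So goodness and the field $Y=\Lambda^*(w\partial_w)$ do not depend on the chart.

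The second components of the $\Lambda_j$ omit a ray and so form a normal family. After passing to a subsequence, $\mathbf e$ is good, because $\Theta\circ\Lambda=\mathrm{id}$ near it. The set of good points is open, and it is closed by the theorems of Vitali and Hurwitz. So every point is good, and $Y$ is holomorphic on $\Omega_Q$.

Fix $y$ and its chart. Since $\Lambda$ is open, $\Lambda(y)\in\mathcal N$. By Lemma 2.5 and the same two theorems, $\Theta_j$ converges to an injective map $\Theta:\mathcal N\to\Omega_Q$. It satisfies
$$\chi\circ\Theta=(z,0),\qquad\Lambda\circ\Theta=\mathrm{id},\qquad Y=\Theta_*(w\partial_w).$$
As $w$ tends to a finite boundary point $w_*$ of the slice of $\mathcal N$ over $z$, the point $\Theta(z,w)$ leaves every compact subset of $\Omega_Q$. Indeed, near a cluster point $y'\in\Omega_Q$, the identity theorem gives $w\circ\chi=0$. The same chart then serves for $y'$, and we would get $(z,w_*)=\Lambda(y')\in\mathcal N$.

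The slices of $\mathcal N$ are half-planes with $0$ on their boundary. Hence $Y\in\mathfrak g(Q)$, and *every maximal integral curve of $iY$ in $\Omega_Q$ is defined on an interval of length exactly $\pi$.*

*Step 4: contradiction.* If $Q$ is circular, transfer $Y$ to $E_d$, where $d=\deg Q$. In either case $Y$ is a nonzero polynomial field tangent to a boundary that contains no complex curve. So, after replacing $Y$ by $-Y$ if necessary, $iY$ points strictly inward on some open piece of the boundary.

The time-$\pi$ map $F$ of $iY$ is defined near this piece. This follows from (3.2) in the non-circular case and from compactness of $\overline{E_d}$ in the circular case. By Step 3, $F$ maps the piece into the boundary. It exchanges the two sides, because an orbit is outside just before time $0$ and inside just before time $\pi$.

For $E_d$ this is impossible, since the Levi form is nonnegative everywhere and positive on a dense set. In the non-circular case, (3.2) gives $F=(\alpha z+\beta,\mu w+q(z))$ with $\alpha,\mu\in\mathbb C^*$. Preservation of the boundary forces $\mu\in\mathbb R$ and $\rho_Q\circ F=\mu\rho_Q$. Exchange of sides forces $\mu<0$. Then $Q^{\rm top}(\alpha z)=\mu Q^{\rm top}(z)$ contradicts Lemma 2.1(a). ∎

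*Proof of Theorem B.* The "if" part is clear. Conversely, let $\psi:\Omega_H\to D$ be biholomorphic, where $D=\{r<0\}$ is bounded and $r$ is a $C^1$ defining function. By Corollary 2.3(b), $H$ is tame. Suppose it is not circular.

Let $\nu=-\nabla r/|\nabla r|$ on a collar $\{-\eta\le r\le0\}$ where $\nabla r\ne0$. Put
$$\mathcal C_R=\{\rho_H\le-R,\ \ \rho_H+|z|^m\le0\}.$$
For large $R$, the set $\psi(\mathcal C_R)$ lies in $\{r>-\eta\}$.

**Claim.** *For large $R$, both $\rho_H$ and $\rho_H+|z|^m$ have negative derivative along $\psi^*\nu$ at every point of $\mathcal C_R$.*

The claim gives a contradiction, as follows. By Peano's theorem, $\nu$ has an integral curve starting at $\psi(0,-R)$. By the claim, this curve cannot leave $\psi(\mathcal C_R)$. But $r$ decreases along it at a rate bounded away from zero, so it reaches $\{r=-\eta\}$.

To prove the claim, take any $y_j\in\mathcal C_{R_j}$ with $R_j\to\infty$. It suffices to verify the conclusion along a subsequence. Write $y_j=g_j(y_j')$, where $g_j\in\operatorname{Aut}(\Omega_H)$ is a dilation followed by an imaginary translation, and $y_j'$ lies in the compact set
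$$\{\rho_H=-1,\ |z|\le1,\ \operatorname{Im}w=0\}.$$
By H. Cartan's theorem on limits of automorphisms, a subsequence of $\psi_j=\psi g_j$ tends to a map into $\partial D$. By Lemma 6.1, this map is a constant $a$. Put $\nu_j=\nu(\psi(y_j))$, so that $\nu_j\to\nu(a)$.

Fix balls $B'\subset B\Subset\Omega_H$ about $\mathbf e$, of radii $t_0<1$ and $2t_0$. Define holomorphic fields
$$X_j=s_j(\psi_j')^{-1}\nu_j,$$
with $s_j>0$ chosen so that $\max_{\overline B}|X_j|=1$. Since $\psi_j'\to0$, we have $s_j\to0$. The complex flow of $X_j$ is
$$G_j(\zeta,y)=\psi_j^{-1}\big(\psi_j(y)+s_j\zeta\nu_j\big).$$
For $|\zeta|<t_0$, it is defined on $B'$ and moves points by at most $|\zeta|$. When $\operatorname{Re}\zeta>0$, the vector $\zeta\nu(a)$ points strictly into $D$. So for large $j$, the map $G_j$ is also defined on any given compact subset of $\{\operatorname{Re}\zeta>0\}\times\Omega_H$ or of $[0,1]\times\Omega_H$. By Lemma 2.5, we may assume $G_j\to G$ on $\{\operatorname{Re}\zeta>0\}\times\Omega_H$.

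Lemma 2.5 and the identity theorem also show that $G_j(t,\cdot)\to\mathrm{id}$ locally uniformly as $j\to\infty$ and $t\downarrow0$. Thus, for compact sets $K\subset\operatorname{int}K'$ in $\Omega_H$, there is $t>0$ with $K\subset G_j(t,K')$ for all large $j$. The identity $X_j\circ G_j=\partial_\zeta G_j$ now bounds $X_j$ on $K$. So we may assume $X_j\to X$ on $\Omega_H$, with $\max_{\overline B}|X|=1$.

For small $\zeta$, the map $G(\zeta,\cdot)$ is the local flow of $X$ on $B'$. By Hurwitz's theorem applied to the Jacobians in $y$, every $G(\zeta,\cdot)$ is locally biholomorphic, hence injective and open. It therefore maps $\Omega_H$ into itself. Thus the flow of $X$ exists for all positive times.

For real $|t|<t_0$, let $\sigma\downarrow0$ in $G(\sigma+it,\cdot)$. By Lemma 2.5 and the theorems of Vitali and Hurwitz, the limit is an injective self-map of $\Omega_H$. It extends the local time-$t$ flow of $iX$ and depends continuously on $t$. These maps satisfy the local group law near $\mathbf e$, hence everywhere. So they are automorphisms, and $iX\in\mathfrak g(H)$.

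Apply Lemma 3.3 to $Y=-iX$. Type (N2) would make the homogeneous polynomial $H$ circular. Hence $X=-c\,\partial_w$ with $c>0$. Both functions in the claim therefore have negative derivative along $X_j$ at $y_j'$ for large $j$. Composition with $g_j$ multiplies each of them by a positive constant, so the same holds for $\psi^*\nu$ at $y_j$. This proves the claim and Theorem B. ∎
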